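# THE FREE ENERGY OF PINNING MODELS THROUGHOUT THE IRRELEVANT DISORDER REGIME

Claude

*Autonomous unpublished manuscript*

*Abstract.* Giacomin and Toninelli found the leading correction that irrelevant Gaussian disorder makes to the free energy of a pinning model near criticality, in the limit of vanishing disorder strength $\beta$. We treat every $\beta$. Below the $L^2$ threshold $\beta_2$ we compute the coefficient of the correction exactly. Between $\beta_2$ and the value $\beta_c$ at which the quenched and annealed critical points separate, the correction is of a larger order, which we determine; its exponent varies continuously with $\beta$. Equality of the critical points always implies equality of the critical exponents and, with exactly one exception, of the critical amplitudes. The interval $(\beta_2,\beta_c)$ is nonempty when the loop exponent satisfies $\alpha\le2/5$, but it can be empty for $\alpha$ slightly below $1/2$. This is how the exception arises.

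**1. Introduction.** The Harris criterion predicts whether a small amount of disorder changes the nature of a phase transition. For pinning models, which are built on a renewal sequence with tail exponent $\alpha$, the prediction is now a theorem. Weak disorder leaves the critical point at its annealed value if and only if the intersection of two independent copies of the renewal is finite [1, 3, 24], which essentially means $\alpha<1/2$. In that case the critical behavior is also the annealed one [1, 24].

Giacomin and Toninelli [13] went one order further. Confirming a perturbative computation [11], they showed that the difference between the annealed and quenched free energies is about $\beta^2/2$ times the square of the contact density. Their statement becomes exact only as $\beta\searrow0$.

Less is known at fixed $\beta$. Cheliotis and den Hollander [7] showed that a single threshold $\beta_c$ separates equal from distinct critical points, and that $\beta_c$ is at least the $L^2$ threshold $\beta_2$. Lacoin [20] showed that the critical points and exponents agree whenever the partition function martingale has a positive limit, in particular for $\beta<\beta_2$. These results do not say whether equal critical points force equal exponents. Nor do they give the size of the correction outside the perturbative regime. We answer both questions here.

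Our guide is the work of Junk [14, 15] and of Junk and Lacoin [16–19] on directed polymers, where the weak disorder phase is described by a moment exponent. The analogy has a limit. For directed polymers it is conjectured in [18] that $\beta_2<\beta_c$ as soon as $\beta_2>0$ and the first meeting time of two walks has a power tail, and a similar expectation is stated in [2]. We show that the corresponding statement for pinning models is false.

## 2. The model and the results.

2.1. *The renewal sequence.* Let $\tau$ be a nondelayed renewal sequence with law $\mathbf P$ and inter-arrival law $K(n)=L(n)n^{-1-\alpha}>0$, where $L$ is slowly varying and $\sum_{n\ge1}K(n)=1$. Put $\overline K(n)=\sum_{j>n}K(j)$ and $u(n)=\mathbf P(n\in\tau)$. For $\alpha\in(0,1)$ one has $u(n)\sim\alpha\sin(\pi\alpha)/(\pi L(n)n^{1-\alpha})$ [9], so that

$$K(n)\asymp \overline K(n)/n,\qquad u(n)\asymp 1/(n\overline K(n)).\tag{2.1}$$

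We use the standard properties of regular variation [4] freely. Throughout we make the assumption of [13], namely

$$\alpha\in(0,1/2]\quad\text{and}\quad U:=\sum_{n\ge1}u(n)^2<\infty,\tag{2.2}$$

and we set $\kappa=1/(1-\alpha)\in(1,2]$.

2.2. *The disordered model.* Let $(\omega_n)$ be independent standard normal variables with law $\mathbb P$. For $\beta>0$ and $h\in\mathbb R$ set

$$Z_{N,\omega}=\mathbf E\Big[e^{\sum_{n=1}^N(\beta\omega_n+h)\mathbf 1_{n\in\tau}};\,N\in\tau\Big],$$

$$\mathrm F(\beta,h)=\lim_N\frac1N\mathbb E\log Z_{N,\omega},\qquad \mu(\beta,h)=-\lim_N\frac1N\log\mathbb E[1/Z_{N,\omega}].$$

The reciprocals of $\mathrm F$ and $\mu$ play the roles of typical and average correlation lengths [13]. The quenched critical point is $h_c(\beta)=\inf\{h:\mathrm F(\beta,h)>0\}$, and the annealed one is $h_c^a(\beta)=-\beta^2/2$.

We take $h=h_c^a(\beta)+\Delta$ with $\Delta>0$ small, and write

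$$b=\mathrm F(0,\Delta),\qquad \rho=\partial_\Delta\mathrm F(0,\Delta),\qquad \ell=\lceil1/b\rceil .$$

Since $\sum_nK(n)e^{-bn}=e^{-\Delta}$ (see [12]),

$$\Delta\asymp\overline K(\ell),\qquad\rho\asymp u(\ell),\qquad b=\rho^{\kappa+o(1)},\qquad\rho^2=o(b).\tag{2.3}$$

The quantities to be estimated are

$$G=b-\mathrm F(\beta,h_c^a(\beta)+\Delta),\qquad G_\mu=b-\mu(\beta,h_c^a(\beta)+\Delta).$$

Jensen's inequality gives $0\le G\le G_\mu$. Both are nondecreasing in $\beta$, by Jensen's inequality after splitting $\beta\omega_n$ into two independent Gaussian parts. The main results of [13] are

$$\lim_{\beta\searrow0}\limsup_{\Delta\searrow0}\Big|\frac{G}{\beta^2\rho^2/2}-1\Big|=0,\qquad G_\mu\le9\beta^2\rho^2\ \text{ for small }\beta,\Delta.\tag{2.4}$$

Below, asymptotic relations refer to $\Delta\searrow0$ at fixed $\beta$. Constants $c,C$ may depend on $K$, $\beta$ and the order of the moments considered, but not on $\Delta$, on lengths or on initial laws.

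2.3. *The exact coefficient.* Put $\sigma^2=e^{\beta^2}-1$, and let $\beta_2$ be the value of $\beta$ for which $\sigma^2U=1$.

THEOREM 2.1. *If $\beta<\beta_2$, then*

$$G\sim\frac{\chi}{2}\,\rho^2\quad\text{and}\quad G_\mu\sim\chi\,\rho^2,\qquad\text{where }\ \chi=\frac{e^{\beta^2}-1}{1-(e^{\beta^2}-1)U}.$$

*If $\beta\ge\beta_2$, then $G/\rho^2\to\infty$.*

Since $\chi\sim\beta^2$ as $\beta\searrow0$, this recovers the limit in (2.4). It also gives the exact range of $\beta$ in which the correction has order $\rho^2$.

2.4. *The whole irrelevant regime.* Write $Z_n$ for $Z_{n,\omega}$ at $h=h_c^a(\beta)$ and define, following [14],

$$q=q(\beta)=\sup\{p\ge1:\ \mathbb E Z_n^p\le1\text{ for all }n\}.$$

THEOREM 2.2. *There is $\beta_c\in[\beta_2,\infty)$ with the following properties.*

1. *If $\beta>\beta_c$, then $q=1$ and $h_c(\beta)>h_c^a(\beta)$.*
2. *If $\beta\le\beta_c$, then $q\ge\kappa$, $h_c(\beta)=h_c^a(\beta)$ and*
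$$\mu(\beta,h_c^a(\beta)+\Delta)\asymp\mathrm F(\beta,h_c^a(\beta)+\Delta)\asymp\mathrm F(0,\Delta).$$
3. *For $\beta\le\beta_c$ these three quantities are asymptotically equivalent, except when $\alpha<1/2$ and $\beta=\beta_c=\beta_2$. In that case*
$$\limsup_{\Delta\searrow0}\mathrm F(\beta,h_c^a(\beta)+\Delta)/\mathrm F(0,\Delta)<1.$$
4. *If $\alpha=1/2$, then $\beta_c=\beta_2$. If $\alpha<1/2$, then $\beta_c>\beta_2$ if and only if $q(\beta_2)=2$.*

THEOREM 2.3. *Suppose $\beta_2<\beta_c$. Then $q$ is a decreasing homeomorphism from $[\beta_2,\beta_c]$ onto $[\kappa,2]$, and*

$$G\asymp G_\mu\asymp\begin{cases}\rho^2\log(1/\rho),&\beta=\beta_2,\\ \rho^{\,q(\beta)},&\beta_2<\beta<\beta_c.\end{cases}$$

*At $\beta=\beta_c$, both $G$ and $G_\mu$ are $o(b)$ and equal to $\rho^{\kappa+o(1)}$.*

Both alternatives occur.

THEOREM 2.4. (a) *If $\alpha\le2/5$, then $\beta_2<\beta_c$.*

(b) *For every $A\ge1$ there is $\alpha_A<1/2$ such that $\beta_c=\beta_2$ whenever $\alpha\in(\alpha_A,1/2)$ and $A^{-1}\le n^{1-\alpha}u(n)\le A$ for all $n\ge1$.*

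Part (b) applies to the law with generating function $1-(1-z)^\alpha$. There $u(n)=\Gamma(n+\alpha)/(\Gamma(\alpha)n!)$, and Gautschi's inequality shows that $A=5$ works for all $\alpha\in[1/3,1/2]$. For $\alpha<2/5$, part (a) is the counterpart of a theorem of Alexander and Berger [2] on pinning on a quenched renewal; our proof is different.

REMARK 2.5. We do not identify the constants in Theorem 2.3, nor the subpolynomial factor at $\beta_c$. We also do not decide, for a general $K$ with $2/5<\alpha<1/2$, whether $q(\beta_2)=2$.

2.5. *On the method.* Heuristically, short stretches of disorder act as single charges with tail exponent $q$. The threshold $q=\kappa$ is then the one found by Lacoin and Sohier [21] for heavy-tailed charges. The main new estimate is Lemma 4.1, which turns this picture into a bound valid for every $\beta$. It builds on the concatenation of high peaks in [16, 18]. Other borrowed ideas are credited where they are used.

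## 3. The tilted martingale and proof of Theorem 2.1.

3.1. *Basic identities.* Put $X_n=e^{\beta\omega_n-\beta^2/2}$, $\xi_n=X_n-1$ and $\mathcal F_n=\sigma(\omega_1,\dots,\omega_n)$. Let $K_b(n)=e^{\Delta-bn}K(n)$. We allow $b=0$, in which case $\Delta=0$ and $\ell=\infty$.

For a probability $\nu$ on $\mathbb N$, let $\mathbf P_b^\nu$ be the law of the $K_b$-renewal whose first point has law $\nu$. Set $u_b^\nu(n)=\mathbf P_b^\nu(n\in\tau)$ and

$$W_n^\nu=\mathbf E_b^\nu\Big[\prod_{j\in\tau\cap[1,n]}X_j\Big],\qquad Y_n^\nu=\mathbf E_b^\nu\Big[\prod_{j\in\tau\cap[1,n)}X_j;\ n\in\tau\Big],\qquad Z_n^\nu=X_nY_n^\nu.$$

When $\nu=K_b$ we write $u_b,W_n^b,Y_n^b,Z_n^b$, with $u_b(0)=Z_0^b=1$, and we drop $b$ when it is $0$. A double index $m,n$ denotes the same quantity for length $n-m$ in the environment shifted by $m$. Note that $Z_{N,\omega}=e^{bN}Z_N^b$.

The sequence $W^\nu$ is a martingale with increments $Y_n^\nu\xi_n$. Put $\pi_n=Y_n^\nu/W_{n-1}^\nu\in[0,1]$ and $\phi(x)=-\mathbb E\log(1+x\xi_1)$. Then

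$$-\mathbb E\log W_N^\nu=\sum_{n\le N}\mathbb E\phi(\pi_n).\tag{3.1}$$

We have $\phi(x)\asymp x^2$ on $[0,1]$, and $\phi(x)\sim\sigma^2x^2/2$ as $x\to0$.

Let $C_0=\sup_{n\le n'}K(n')/K(n)<\infty$. Let $\mathcal A_b$ be the set of probabilities $\nu$ such that

$$\nu(j')\le C_0e^{-b(j'-j)}\nu(j)\quad\text{for all }j\le j'.$$

This condition holds for $K_b$ and is preserved by shifts and positive combinations. Decomposing on the last renewal up to time $k$ therefore gives the following *Markov property*. If $\nu\in\mathcal A_b$, there is an $\mathcal F_k$-measurable $\nu_k\in\mathcal A_b$ such that $W^\nu_{k+n}/W_k^\nu$ and $Y^\nu_{k+n}/W_k^\nu$ equal $W_n^{\nu_k}$ and $Y_n^{\nu_k}$ in the environment shifted by $k$.

In particular $\pi_n=\nu_{n-1}(1)\ge(1-e^{-b})/C_0$. Thus, for $b>0$, $Z_N^b$ may be replaced by $W_N^b$ in computing $\mathrm F$ and $\mu$. Applying the Markov property at the multiples of $N$ yields

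$$\inf_\nu\mathbb E[-\log W_N^\nu]\le NG\le\sup_\nu\mathbb E[-\log W_N^\nu],\tag{3.2}$$

$$\inf_\nu\log\mathbb E[1/W_N^\nu]\le NG_\mu\le\sup_\nu\log\mathbb E[1/W_N^\nu].\tag{3.3}$$

Here and below, $\nu$ ranges over $\mathcal A_b$.

Next expand $\prod(1+\xi_j)$ and sort the terms by their first index beyond $k$. For $0\le k<n$ this gives

$$Y_n^\nu=\sum_{m=k+1}^nA_k(m)D_{m,n},\qquad D_{n,n}=1,\quad D_{m,n}=\xi_mY^b_{m,n}\ \ (m<n),\tag{3.4}$$

where

$$A_k(m)=\mathbb E[Y_m^\nu|\mathcal F_k]=u_b^\nu(m)+\sum_{a=1}^kY_a^\nu\xi_a\,u_b(m-a)=W_k^\nu\,u_b^{\nu_k}(m-k).\tag{3.5}$$

The $D_{m,n}$ with $m>k$ are independent of $\mathcal F_k$. By time reversal, $(D_{n-j,n})_{j\ge1}$ has the law of the martingale differences $(Y_j^b\xi_j)_{j\ge1}$.

Put $d(0)=1$ and $d(n)=\sigma^2\mathbb EY_n^2$. By (3.5), $d$ is the renewal function of the kernel $\sigma^2u(\cdot)^2$, and $\mathbb EW_n^2=\sum_{j\le n}d(j)$. Hence $\mathbb EW_n^2\uparrow(1-\sigma^2U)^{-1}$ if $\beta<\beta_2$, while $d$ grows exponentially if $\beta>\beta_2$. At $\beta=\beta_2$ we have $d\le1$, and renewal theory [4, Section 8.6] gives

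$$\sigma^2\mathbb EW_n^2\le\frac1{\sum_{j>n}u(j)^2},\qquad\sigma^2\mathbb EW_n^2\sim\frac{\sin(2\pi\alpha)}{\pi\,n\,u(n)^2}\ \text{ if }\alpha<\tfrac12.\tag{3.6}$$

The following estimates are proved in Section 7.

LEMMA 3.1. *For small $b$ and uniformly in $\nu\in\mathcal A_b$:*

(a) *for all $r,M>0$, $\mathbf E[e^{r\Delta|\tau\cap[1,M\ell]|}]\le C_{r,M}$;*

(b) *$u_b^\nu(n)\le Cu(n\wedge\ell)$ for $n\ge1$ (also when $b=0$), and $u_b^\nu(n)\ge c\rho$ for $n\ge\ell$;*

(c) *$\sum_{n\ge1}(u_b(n)-\rho)^2\to U$, and*
$$\limsup_{b\searrow0}\,\sup_\nu\sum_{n\ge r}(u_b^\nu(n)-\rho)^2\le C\sum_{n\ge r}u(n)^2\quad\text{for all }r\ge1.$$

Lower tails are controlled by convexity, as in [23].

LEMMA 3.2. *Let $V$ be a finite positive combination of exponentials of linear forms in $\omega$, with $\mathbb EV=1$. If $\mathbb P(V>\delta)\ge\delta$ for some $\delta\in(0,1)$, then $\mathbb EV^{-\theta}\le C(\delta,\theta)$ for all $\theta>0$. An upper bound on $\mathbb EV^p$ for some $p>1$, or on $\mathbb E[-\log V]$, provides such a $\delta$.*

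PROOF. The function $\log V$ is convex. By Ehrhard's inequality [10], $g(t)=\Phi^{-1}(\mathbb P(\log V\le t))$ is concave, where $\Phi$ is the normal distribution function. We have $g(\log\delta)\le\Phi^{-1}(1-\delta)$ and, by Markov's inequality, $g(\log(2/\delta))\ge\Phi^{-1}(1-\delta/2)$. So $g$ has slope at least $c(\delta)>0$ to the left of $\log\delta$, and $\log V$ has a Gaussian lower tail. The last assertion follows from the Paley–Zygmund and Markov inequalities. □

3.2. *Proof of Theorem 2.1.* The second assertion follows from the first by monotonicity in $\beta$, since $\chi\to\infty$ as $\beta\uparrow\beta_2$. So let $\beta<\beta_2$, fix $M\ge1$ and put $N=\lceil M/\rho^2\rceil$.

By (3.5), $y(n)=\mathbb E(Y_n^\nu)^2$ satisfies

$$y(n)=u_b^\nu(n)^2+\sigma^2\sum_{1\le a<n}y(a)u_b(n-a)^2.$$

By Lemma 3.1(c),

$$\limsup_{b\searrow0}\sum_{n\ge1}e^{-\lambda\rho^2n}u_b(n)^2\le(\sqrt U+\lambda^{-1/2})^2,$$

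which is less than $\sigma^{-2}$ for large $\lambda$. Summing the recursion against $e^{-\lambda\rho^2n}$, and then applying Lemma 3.2, we obtain

$$\sum_{n\le N}y(n)\le C_M,\qquad \max_{n\le N}\mathbb E(W_n^\nu)^{-2}\le C_M.\tag{3.7}$$

By Doob's inequality, $\max_{n\le N}1/W_n^\nu$ is tight.

Fix an integer $r$. Call a quantity *negligible* if it tends to $0$ in probability, uniformly in $\nu$, when $\Delta\searrow0$ and then $r\to\infty$. For $n>r$ set

$$H_n=\sum_{m=n-r+1}^nD_{m,n},\qquad\mathcal R_n=Y_n^\nu-\rho W^\nu_{n-r}H_n.$$

Use (3.4) and (3.5) with $k=n-r$. By orthogonality,

$$\mathbb E\mathcal R_n^2=\sum_{j<r}\mathbb ED_{n-j,n}^2\Big[(u_b^\nu(n-j)-\rho)^2+\sigma^2\sum_{a\le n-r}y(a)(u_b(n-j-a)-\rho)^2\Big].$$

Hence, by (3.7) and Lemma 3.1(c),

$$\limsup_{\Delta\searrow0}\,\sup_\nu\sum_{r<n\le N}\mathbb E\mathcal R_n^2\le C_M\sum_{j<r}d(j)\sum_{i\ge r-j}u(i)^2.$$

The right-hand side vanishes as $r\to\infty$, because $d$ is summable.

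The sequence $(H_n)$ is stationary and $r$-dependent. Its marginal is the law of $W^b_{r-1}$, whose moments are bounded as $b\searrow0$. So $\max_{r<n\le N}\rho H_n$ and $\sigma^2\rho^2\sum_{r<n\le N}H_n^2-M\chi$ are negligible. Moreover

$$W^\nu_{n-1}(\pi_n-\rho H_n)=\mathcal R_n+\rho H_n(W^\nu_{n-r}-W^\nu_{n-1}),$$

and $\sum_{r<n\le N}\mathbb E(W^\nu_{n-r}-W^\nu_{n-1})^2\le rC_M$. Therefore $\sum_{r<n\le N}(\pi_n-\rho H_n)^2$ is negligible. It follows that

$$\max_{r<n\le N}\pi_n\quad\text{and}\quad\sigma^2\sum_{r<n\le N}\pi_n^2-M\chi\quad\text{are negligible.}$$

Let $\psi(x)=\log\mathbb E[(1+x\xi_1)^{-1}]\ge0$, so that $\psi(x)\sim\sigma^2x^2$. Put

$$\Sigma=\sum_{r<n\le N}\phi(\pi_n),\qquad\Sigma'=\sum_{r<n\le N}\psi(\pi_n).$$

Then $\Sigma-M\chi/2$ and $\Sigma'-M\chi$ are negligible, and

$$\mathbb E[-\log W_N^\nu]=\mathbb E[-\log W_r^\nu]+\mathbb E\Sigma,\qquad\mathbb E[e^{-\Sigma'}/W_N^\nu]=\mathbb E[1/W_r^\nu].$$

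We may pass to the limit in both identities. For the second, $1/W_N^\nu$ is bounded in $L^2$. For the first, the Markov property and (3.7) give $\mathbb E[\sum_{m=n}^N\phi(\pi_m)|\mathcal F_{n-1}]\le C_M$, and so $\mathbb E\Sigma^2\le2C_M^2$.

Finally, (3.7) with $M=1$ shows that, for small $\Delta$,

$$0\le\mathbb E[-\log W_r^\nu]\le\log\mathbb E[1/W_r^\nu]\le C,$$

with $C$ independent of $r$ and $M$. By (3.2) and (3.3), all limit points of $G/\rho^2-\chi/2$ and of $G_\mu/\rho^2-\chi$ lie in $[0,C/M]$. Let $M\to\infty$. □

## 4. The moment exponent and the critical point.

4.1. *Counting peaks.* Since $Z_{n+m}\ge Z_nZ_{n,n+m}$, the sequence $\mathbb EZ_n^p$ is supermultiplicative. It is at most $1$ for $1\le p\le q$, and it grows exponentially along a subsequence for $p>q$. In particular, $q\ge2$ if and only if $\beta\le\beta_2$. Taking $n=1$ gives $q\le1+2\beta^{-2}\log(1/K(1))$.

As in [15], hypercontractivity gives monotonicity. For $\beta'<\beta$, the variable $Z_n$ at $\beta'$ is the image of $Z_n$ at $\beta$ under the Ornstein–Uhlenbeck operator with correlation $\beta'/\beta$. By Nelson's theorem [22], this operator is a contraction from $L^p$ to $L^{p'}$ when $p'-1=(p-1)\beta^2/\beta'^2$. Thus

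$$\beta\mapsto\beta^2(q(\beta)-1)\ \text{ is nonincreasing.}\tag{4.1}$$

Since each $\mathbb EZ_n^p$ is continuous in $\beta$, the function $q$ is left-continuous.

LEMMA 4.1. *For all $t,x,\varepsilon>0$ and $R\ge1$,*

$$\mathbb P(\exists n\ge0:Z_n\ge t)\le t^{-q},\qquad\sum_{n=1}^R\mathbb P(Z_n\ge x)\le C_\varepsilon R^\varepsilon x^{-q}.$$

PROOF. Let $t>1$ and $a_N=\mathbb P(\exists n\le N:Z_n\ge t)$. Restarting $k$ times at the first passage above $t$ gives

$$a_N^k\le\mathbb P(\exists n\le kN:Z_n\ge t^k)\le kNt^{-kq}.$$

Letting $k\to\infty$ proves the first bound.

Fix $p>q$. There are $s_0\ge1$ and $t_0>1$ with $\mathbb P(Z_{s_0}\ge t_0)\ge t_0^{-p}$, for otherwise all moments of order less than $p$ would be bounded. Let $k\ge1$ be minimal with $t:=t_0^k\ge R$, and put $s=ks_0$. Then $a:=\mathbb P(Z_s\ge t)$ lies in $[t^{-p},1/R]$.

Let $n$ run over one residue class modulo $s$ in $[1,R]$. Put $\mathcal E_n=\{Z_n\ge x,\ Z_{n,n+s}\ge t\}$ and $\mathcal E=\bigcup_n\mathcal E_n$. The events $\mathcal E_m$ with $m<n$ belong to $\mathcal F_n$, so

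$$\mathbb P(\mathcal E)=a\sum_n\mathbb P(Z_n\ge x,\text{ no }\mathcal E_m\text{ with }m<n)\ge a\sum_n\mathbb P(Z_n\ge x)-aR\,\mathbb P(\mathcal E).$$

By the first bound, $\mathbb P(\mathcal E)\le(xt)^{-q}$. Summing over the classes gives

$$\sum_{n\le R}\mathbb P(Z_n\ge x)\le2st^{p-q}x^{-q}.$$

Since $s=O(\log(2R))$ and $t\le t_0R$, it remains to take $p$ close to $q$. □

Integrating over $x\ge R^{-1/q}$, we get

$$S_p(R):=\sum_{n=1}^R\mathbb EZ_n^p\le R^{1-p/q+o(1)}\qquad(0<p<q).\tag{4.2}$$

Now $S_1(R)=R^{\alpha+o(1)}$, so $q>1$ implies $q\ge\kappa$. Define

$$\beta_c=\max\{\beta:q(\beta)\ge\kappa\}\in[\beta_2,\infty).$$

Then $q=1$ for $\beta>\beta_c$. If $\alpha=1/2$, then $\kappa=2$ and so $\beta_c=\beta_2$.

PROPOSITION 4.2. *If $q=1$, then $h_c(\beta)>h_c^a(\beta)$.*

PROOF. We verify the fractional moment criterion of [8]. Put $y=R^{\alpha/2}$. By Lemma 4.1,

$$\sum_{j=1}^R\mathbb E[Z_j\wedge e^y]\le1+C_\varepsilon R^\varepsilon(y+\log R)=o(S_1(R)).$$

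So, for large $R$,

$$\sum_{j=0}^R\overline K(R-j)\,\mathbb E[Z_j;Z_j>e^y]\ge\tfrac12\overline K(R)S_1(R)\ge c.\tag{4.3}$$

For $\gamma>1/(1+\alpha)$ consider

$$\Psi(\gamma)=\sum_{0\le j\le R<n}\mathbb E\big[(Z_jK(n-j)X_n)^\gamma\big].$$

We have $\Psi(1)=\sum_ju(j)\overline K(R-j)=1$ and

$$\Psi'(1)=\sum_{j\le R}\overline K(R-j)\mathbb E[Z_j\log Z_j]+\sum_{j\le R<n}u(j)K(n-j)\log K(n-j)+\frac{\beta^2}2.$$

The second sum is at least $-C\log R$, because $\sum_{m>i}K(m)|\log K(m)|\le C\overline K(i)\log(i+2)$. For the first sum, use (4.3) and

$$z\log z\ge yz\mathbf 1_{z>e^y}-z\log R-1/R.$$

We find $\Psi'(1)\ge cy-C\log R>0$ for large $R$. Hence there are $\gamma<1$ and $\Delta>0$ with $e^{\gamma\Delta(R+1)}\Psi(\gamma)\le1$.

For $N>R$, decompose $Z_{N,\omega}$ according to the jump that crosses $R$, and use subadditivity of $z^\gamma$. This gives $\mathbb EZ_{N,\omega}^\gamma\le\max_{0\le i<N}\mathbb EZ_{i,\omega}^\gamma$. These moments are therefore bounded, and $\mathrm F(\beta,h_c^a(\beta)+\Delta)=0$. □

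4.2. *Block estimates.* For a probability $\lambda$ on $\mathbb N$ and a function $f$ of $\tau\cap[1,N]$, put

$$\mathcal W_N^\lambda[f]=\mathbf E_0^\lambda\Big[f\prod_{j\in\tau\cap[1,N]}X_j\Big],\qquad\mathcal W_N^\lambda=\mathcal W_N^\lambda[1].$$

Write $\mathcal N=|\tau\cap[1,N]|$. Let $\lambda_s$ be the probability on $\{1,\dots,s\}$ proportional to $\overline K(a-1)$. By (2.1), $\lambda_s(a)\asymp u(s)\overline K(a-1)$.

LEMMA 4.3. *We have $\sup_{s\ge2}\|\mathcal W_s^{\lambda_s}\|_q<\infty$.*

PROOF. Cut $(0,(2k+1)s]$ into intervals of length $s$. Call the even ones blocks and the odd ones spacers, and average $Z_{(2k+1)s}$ over the disorder in the spacers.

Suppose a trajectory leaves a block at distance $x<s$ from its right end, and enters the next block at its $a$th site. The total weight of doing so while visiting the spacer is

$$\sum_{1\le n\le n'\le s}K(x+n)u(n'-n)K(s-n'+a)\ge c\,\overline K(x)u(s)\overline K(a-1)\ge c\,\overline K(x)\lambda_s(a),$$

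as one sees by keeping the terms with $n\le s/2<n'$. So the averaged partition function is at least $c_sc^k$ times a product of $k$ independent copies of $\mathcal W_s^{\lambda_s}$, where $c_s>0$ does not depend on $k$. Its $L^q$ norm is at most $1$. Let $k\to\infty$. □

For $s\le N$ define

$$B_{s,N}=K(s)\sum_{a=1}^s\ \sum_{\substack{N-s<m\le N\\ m\ge a}}X_a\,e^{b(m-a)}Z^b_{a,m}.$$

Consider blocks of length $N$ separated by gaps of length $s$. Keep only the trajectories that avoid the gaps, enter each block in its first $s$ sites and leave it from its last $s$ sites. Each connecting jump has probability at least $cK(s)$. Hence, at $h=h_c^a(\beta)+\Delta$,

$$(N+s)\,\mu\ge-\log\mathbb E[1/B_{s,N}]-C.\tag{4.4}$$

PROPOSITION 4.4. *If $q>1$, then $\mu(\beta,h_c^a(\beta)+\Delta)\ge cb$ for small $\Delta$.*

PROOF. Let $k=\lfloor\varepsilon/\overline K(s)\rfloor$. Obtain $B'$ from $B_{s,s}$ by setting $\Delta=0$ and keeping only the trajectories that make at least $k$ jumps between $a$ and $m$. Then $B_{s,s}\ge e^{\Delta k}B'$ and $B'\le C\mathcal W_s^{\lambda_s}$. By (2.1),

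$$\mathbb EB'\ge K(s)\Big(\sum_{a=1}^s\sum_{n=0}^{s-a}u(n)-sk\Big)\ge c-C\varepsilon.$$

Fix $\varepsilon$ so that this is positive. Lemmas 4.3 and 3.2 give $\mathbb E[1/B']\le C$, and so $2s\mu\ge\Delta k-C$ by (4.4). Take $s=M\ell$. By (2.3), $\liminf\Delta k\ge cM^\alpha$, and it suffices to fix $M$ large. □

PROPOSITION 4.5. *Let $\upsilon$ be uniform on $\{1,\dots,\ell\}$. Suppose that, for some $p>1$ and every $M\in\mathbb N$, $\|\mathcal W^\upsilon_{M\ell}-1\|_p\to0$. Then $G_\mu=o(b)$.*

PROOF. Let $N=M\ell$ with $M\ge3$, and let $B=B_{\ell,N}$. By Lemma 3.1(b), $\mathbb EB\ge ce^{bN}$ with $c$ independent of $M$. Also $B=\mathcal W_N^\upsilon[f]$, where

$$f=\frac{\ell K(\ell)}{\overline K(N-m)}\mathbf 1_{m>N-\ell}\,e^{\Delta(\mathcal N-1)}\le Ce^{\Delta\mathcal N}$$

and $m$ is the last point of $\tau$ in $[1,N]$. By Lemma 3.1(a), $f$ is bounded in $L^2(\mathbf P_0^\upsilon)$.

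For $\Lambda>0$, the martingale $\mathbb E[\mathcal W_N^\upsilon[f\wedge\Lambda]\,|\,\mathcal F_n]$ is a transform of $\mathcal W_n^\upsilon$ by a predictable sequence with values in $[0,\Lambda]$. Burkholder's inequality gives

$$\mathbb E|B-\mathbb EB|\le C\Lambda\|\mathcal W_N^\upsilon-1\|_p+2\,\mathbf E_0^\upsilon[f;f>\Lambda].$$

So $\mathbb E|B-\mathbb EB|\to0$. For small $\Delta$, Lemma 3.2 with $\delta=1/2$ yields $\mathbb E[1/B]\le Ce^{-bN}$, with $C$ independent of $M$. By (4.4), $\mu\ge b(M-C)/(M+1)$. Let $M\to\infty$. □

PROPOSITION 4.6. *If $\alpha<1/2$, $\beta=\beta_2$ and $q>2$, then $G\ge cb$.*

PROOF. Let $I=(\ell,2\ell]$, and let $V$ be the conditional expectation of $W^\nu_{2\ell}$ given $(\omega_n)_{n\in I}$. Then

$$V=1+\sum_{a\in I}u_b^\nu(a)\xi_aW^b_{a,2\ell}.$$

Since $Y_n^b\ge e^{-bn}Y_n$, Lemma 3.1(b) and (3.6) give

$$\operatorname{Var}V\ge c\rho^2\ell\,\mathbb EW_{\lfloor\ell/2\rfloor}^2\ge c.$$

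Under $\mathbf P_b^\nu$, the probability that $\ell+a$ is the first point of $\tau$ in $I$ is

$$\nu(\ell+a)+\sum_{j=1}^\ell u_b^\nu(j)K_b(\ell+a-j)\le\frac C\ell+Cu(\ell)\overline K(a-1)\le C\lambda_\ell(a).$$

Here we used $\nu(j)\le C_0/j$ and split the sum at $j=\ell/2$. Hence $V\le1+C\mathcal W_\ell^{\lambda_\ell}[e^{\Delta\mathcal N}]$, in the environment shifted by $\ell$.

Fix $p\in(2,q)$ and define $r$ by $1/p=(1-1/r)/q+1/r$. Two applications of Hölder's inequality, followed by Lemmas 4.3 and 3.1(a), give

$$\|\mathcal W_\ell^{\lambda_\ell}[e^{\Delta\mathcal N}]\|_p\le\|\mathcal W_\ell^{\lambda_\ell}\|_q^{1-1/r}\,\mathbf E_0^{\lambda_\ell}[e^{r\Delta\mathcal N}]^{1/r}\le C.$$

By the Paley–Zygmund inequality, $\mathbb P(|V-1|\ge c)\ge c$. Therefore

$$\mathbb E[-\log W^\nu_{2\ell}]\ge\mathbb E[V-1-\log V]\ge c,$$

and (3.2) concludes the proof. □

## 5. Beyond the second moment.

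5.1. *Moments and tails.* We use the von Bahr–Esseen inequality [25]: $\mathbb E|\sum_i\eta_i|^p\le2\sum_i\mathbb E|\eta_i|^p$ for martingale differences $\eta_i$ and $1\le p\le2$. The next result is related to the estimates in [15, 19].

PROPOSITION 5.1. *Suppose $\kappa<q\le2$, and let $p<q$ be close enough to $q$. Then $q(\beta')\ge p$ for some $\beta'>\beta$. Moreover, for $b\ge0$ small, $\nu\in\mathcal A_b$ and $n\le3\ell$,*

$$\mathbb E(Y_n^\nu)^p\le Cu(n)^p.\tag{5.1}$$

PROOF. Take $p\in(\kappa,q)$, so that $u^p$ is summable. Put $y(n)=\mathbb E(Y_n^b)^p$ and $y(0)=1$. Apply the von Bahr–Esseen inequality to (3.4) and then to (3.5). For $k<n\le3\ell$ we get

$$y(n)\le\sum_{m=k+1}^nc_k(m)y(n-m),\qquad c_k(m)=C_1\sum_{a=0}^ky(a)u(m-a)^p,$$

where $C_1$ is independent of $k$ and locally uniform in $\beta$. At $b=0$, by (4.2),

$$\frac1R\sum_{k<R}\sum_{m>k}c_k(m)\le\frac CR(1+S_p(R))\sum_{i<R}\sum_{j>i}u(j)^p\le R^{2-p/q-p/\kappa+o(1)}.$$

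This tends to $0$ if $p$ is close to $q$.

Choose $\eta\le1/2$ such that $\eta u(i)^p\le u(n)^p/2$ whenever $n/2\le i\le n$. Fix $k$ with $\sum_{m>k}c_k(m)<\eta$. This condition involves only $y(0),\dots,y(k)$, so it persists for small $b$ and for $\beta'$ near $\beta$.

For such parameters, summing the recursion gives $\sum_{n\le3\ell}y(n)\le C$. Splitting the recursion at $m=n/2$ then gives

$$y(n)\le\eta\max_{n/2\le i<n}y(i)+Cu(n)^p.$$

By induction, $y(n)\le Cu(n)^p$. At $b=0$ this shows that $q(\beta')\ge p$. Finally, (3.4) with $k=0$ and Lemma 3.1(b) give

$$\mathbb E(Y_n^\nu)^p\le C\sum_{m=1}^nu(m)^pu(n-m)^p\le Cu(n)^p.\qquad\square$$

In the rest of this subsection $b=0$. Put $W^*=\sup_nW_n$ and $Y^*=\sup_nY_n$. For $t\ge1$ let

$$T_t=\inf\{n:W_n>t\},\qquad\zeta(t)=\mathbb P(T_t<\infty).$$

Since $Y_n=\sum_{j<n}Z_jK(n-j)\le\max_{0\le j<n}Z_j$, Lemma 4.1 gives $\mathbb P(Y^*>t)\le t^{-q}$ for all $t>0$.

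On $\{T_t\ge n\}$, the event $\{T_t=n\}$ has the form $\{X_n>x\}$ with $x\ge1$ predictable, and on it $W_n\le tX_n/x$. For a lognormal variable, $\sup_{x\ge1}\mathbb E[(X_1/x)^3\,|\,X_1>x]<\infty$. Thus

$$\mathbb E[W_{T_t}^p;T_t<\infty]\le Ct^p\zeta(t)\qquad(1\le p\le3).\tag{5.2}$$

The same argument applies to the first passage of $Z_n$ above $t$.

The following is the pinning analogue of tail estimates in [16, 17]. The quadratic functional in part (a) goes back to [6], and the lower bound on $\zeta$ follows [14, 17].

PROPOSITION 5.2. (a) *If $\beta_2<\beta\le\beta_c$, then $\zeta(t)\le Ct^{-q}$.*

(b) *If $\kappa<q\le2$, then $\zeta(t)\asymp\mathbb P(Y^*>t)\asymp t^{-q}$ for $t\ge1$.*

PROOF. (a) Take $\nu=K$ in (3.5) and put $\Gamma_n=\sum_{m>n}A_n(m)^2$. We have $A_{n-1}(n)=Y_n$ and $A_n(m)=A_{n-1}(m)+Y_n\xi_nu(m-n)$. Hence

$$\Gamma_n-(\sigma^2U-1)\sum_{j\le n}Y_j^2$$

is a martingale. Since $\sigma^2U>1$, every bounded stopping time $T$ satisfies

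$$\mathbb EW_T^2=1+\sigma^2\mathbb E\sum_{j\le T}Y_j^2\le1+C\,\mathbb E\Gamma_T.$$

Let $u^{[a]}$ be the renewal function for the initial law $K(a+\cdot)/\overline K(a)$. Then

$$A_n(n+\cdot)=\sum_{j=0}^nZ_j\overline K(n-j)u^{[n-j]},\qquad W_n=\sum_{j=0}^nZ_j\overline K(n-j).$$

By Lemma 3.1(b) and dominated convergence, $\|u^{[a]}\|_{\ell^2}\to0$ as $a\to\infty$. So, for every $\varepsilon>0$,

$$\Gamma_n^{1/2}\le\varepsilon W_n+C_\varepsilon\max_{0\le j\le n}Z_j.$$

Taking $\varepsilon$ small gives $\mathbb EW_T^2\le C\,\mathbb E\max_{0\le j\le T}Z_j^2$.

Apply this to the first passage time of $Z$ above $t$, truncated at an arbitrary deterministic time. By Lemma 4.1, the overshoot bound and $q<2$, the right-hand side is at most $Ct^{2-q}$. Doob's inequality gives $\zeta(t)\le t^{-q}+Ct^{-q}$.

(b) For $p\in(q,3]$, the sequence $m_n=\mathbb EW_n^p\ge\mathbb EZ_n^p$ increases to infinity. Any $W_n^\nu$ is a convex combination of $1$ and the variables $X_jW_{j,n}$, so $\mathbb E(W_n^\nu)^p\le Cm_n$. The Markov property at $T_t$ and (5.2) give

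$$m_n\le t^p+Ct^p\zeta(t)m_n,$$

uniformly in $p$. Letting $n\to\infty$ and then $p\downarrow q$ yields $\zeta(t)\ge ct^{-q}$.

Now take $p$ as in Proposition 5.1, $\Lambda\ge2$ and $\varepsilon>0$. Suppose that $W^*>\Lambda t$ and $Y^*\le\varepsilon t$. Then either $W_{T_t}>\Lambda t/2$, or the martingale $\sum_{T_t<j\le n}Y_j\mathbf 1_{Y_j\le\varepsilon t}\,\xi_j$ exceeds $\Lambda t/2$. By (5.1) and (5.2), its expected bracket is at most $C\varepsilon^{2-p}t^2\zeta(t)$. Hence

$$\zeta(\Lambda t)\le C(\Lambda^{-3}+\Lambda^{-2}\varepsilon^{2-p})\zeta(t)+\mathbb P(Y^*>\varepsilon t).$$

Put $g(t)=t^q\zeta(t)$. Since $q\le2$, for every $\eta>0$ we can choose $\Lambda$ and $\varepsilon$ so that

$$g(\Lambda t)\le\eta g(t)+(\Lambda t)^q\,\mathbb P(Y^*>\varepsilon t).$$

The choice $\eta=1/2$ shows that $g$ is bounded. The choice $\eta=\inf g/(2\sup g)$ then gives the lower bound on the tail of $Y^*$. □

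5.2. *Proof of Theorem 2.2.* Items 1 and 2 follow from Propositions 4.2 and 4.4.

Let $\beta_2<\beta\le\beta_c$. By Proposition 5.2(a), $W_n$ converges in $L^p$ for $1<p<q$. Since

$$\mathcal W_N^\upsilon=\mathbb E\Big[\frac1\ell\sum_{a\le\ell}X_aW_{a,\infty}\,\Big|\,\mathcal F_N\Big]\qquad(N\ge\ell),$$

the $L^p$ ergodic theorem verifies the hypothesis of Proposition 4.5. So $G_\mu=o(b)$. By monotonicity, this holds for all $\beta\le\beta_c$ when $\beta_2<\beta_c$. For $\beta<\beta_2$ it holds in any case, by Theorem 2.1.

Let $\alpha=1/2$ and $\beta=\beta_2$, and put $N=M\ell$. We have $u_0^\upsilon(a)\le Cu(\ell)$ for $a\le N$. By (3.6),

$$\operatorname{Var}\mathcal W_N^\upsilon=\sigma^2\sum_{a\le N}u_0^\upsilon(a)^2\,\mathbb EW_{N-a}^2\le\frac{CNu(\ell)^2}{\sum_{j>N}u(j)^2}.$$

This tends to $0$ by Karamata's theorem, since $u^2$ is regularly varying with index $-1$. Again $G_\mu=o(b)$.

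Finally, let $\alpha<1/2$. If $q(\beta_2)=2$, Proposition 5.1 gives $\beta_c>\beta_2$. If $q(\beta_2)>2$, Proposition 4.6 gives $G\ge cb$ at $\beta_2$. By the paragraph on $\beta_2<\beta\le\beta_c$, this forces $\beta_c=\beta_2$. Items 3 and 4 follow. □

5.3. *Proof of Theorem 2.3.* We know that $q(\beta_2)=2$. By (4.1), $q$ is strictly decreasing on $[\beta_2,\beta_c]$. It is left-continuous, and by Proposition 5.1 it is right-continuous wherever $q\in(\kappa,2]$. Since $q=1$ beyond $\beta_c$, this forces $q(\beta_c)=\kappa$.

Fix $\beta\in[\beta_2,\beta_c)$ and put

$$\Theta=\rho^2\int_1^{1/\rho}t^{1-q}\,dt.$$

We show that $c\Theta\le G\le G_\mu\le C\Theta$. The statement at $\beta_c$ then follows from monotonicity in $\beta$ and Theorem 2.2.

Let $J=\lfloor1/\Delta\rfloor\le\ell$. For $j\le J$ we have $e^{-1}Y_j\le Y_j^b\le eY_j$. Take $p<q$ as in Proposition 5.1. By (2.3),

$$\sum_{j>J}u(j)^p=\rho^{\alpha(p-\kappa)+o(1)}.\tag{5.3}$$

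By (5.1), $W_n^\nu$ is bounded in $L^p$ for $n\le3\ell$. By Lemma 3.2, its negative moments are bounded in the same range.

*Upper bound.* Let $n=3\ell$, $\widehat Y=Y_n^\nu/W_\ell^\nu$ and $\widehat W=W_{n-1}^\nu/W_\ell^\nu$. Then

$$\pi_n^2\le(1\wedge\widehat Y^2)(1\vee\widehat W^{-2}).$$

Given $\mathcal F_\ell$, the first factor is increasing in $\omega$ and the second is decreasing. The Harris correlation inequality gives $\mathbb E\pi_n^2\le C\,\mathbb E[1\wedge\widehat Y^2]$.

By (3.4), $\widehat Y=\mathcal M+\mathcal R/W_\ell^\nu$, where

$$\mathcal M=\sum_{j=0}^Ju_b^{\nu_\ell}(2\ell-j)D_{n-j,n},\qquad\mathcal R=\sum_{\ell<m<n-J}A_\ell(m)D_{m,n}.$$

For $m$ in the second sum, (5.1) gives $\mathbb EA_\ell(m)^p\le C\rho^p$. So, by (5.1) and (5.3),

$$\mathbb E|\mathcal R|^p\le\rho^{p+\alpha(p-\kappa)+o(1)}.$$

For $p'<p$, Hölder's inequality gives $\mathbb E|\mathcal R/W_\ell^\nu|^{p'}\le C\|\mathcal R\|_p^{p'}$. This is $o(\rho^q)$ when $p$ and $p'$ are close to $q$.

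The coefficients in $\mathcal M$ are at most $C\rho$. A martingale $M$ started at $0$ satisfies $\mathbb E[1\wedge M^2]\le2\,\mathbb E[1\wedge\langle M\rangle]$, as one sees by stopping it before its bracket exceeds $1$. With $T=T_{1/\rho}$, time reversal gives

$$\mathbb E[1\wedge\mathcal M^2]\le C\rho^2+C\,\mathbb E\Big[1\wedge\rho^2\sum_{j\ge1}Y_j^2\Big]\le C\zeta(1/\rho)+C\rho^2\,\mathbb E\sup_kW_{T\wedge k}^2\le C\Theta.$$

The last step uses (5.2) and Proposition 5.2(b).

Thus $\mathbb E\pi_n^2\le C\Theta$. By the Markov property this holds for all $n\ge3\ell$. So (3.1) gives $\mathbb E[-\log W_N^\nu]\le C+CN\Theta$ for all $N$. Taking $N=\lceil1/\Theta\rceil$, Lemma 3.2 and (3.3) yield $G_\mu\le C\Theta$.

*Lower bound.* Let $N=3\ell$ and $T=\inf\{n:W_n^\nu>2\}$. For $n\le T$ we have $\pi_n\ge Y_n^\nu/2$. By the Markov property and (5.1),

$$\mathbb E\sum_{T<n\le N}(Y_n^\nu)^p\le C\,\mathbb E[(W_T^\nu)^p;T<N]\le C\,\mathbb E(W^\nu_{T\wedge N}-1)^2=C\sigma^2\,\mathbb E\sum_{n\le T\wedge N}(Y_n^\nu)^2.$$

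Together with (3.1), these facts give

$$\mathbb E[-\log W_N^\nu]\ge c\sum_{n\le N}\mathbb E[1\wedge(Y_n^\nu)^2].\tag{5.4}$$

Let $2\ell\le n\le3\ell$ and $1\le t\le1/\rho$. For $1\le j\le J$ we have $Y_n^\nu\ge e^{-1}Z^\nu_{n-j}Y_{n-j,n}$. The event that $j$ is the smallest index with $Y_{n-j,n}>t$ is independent of $\mathcal F_{n-j}$. Moreover $\mathbb P(Z^\nu_{n-j}\ge c\rho)\ge c$, by Lemma 3.1(b), (5.1) and the Paley–Zygmund inequality. Hence

$$\mathbb P(Y_n^\nu>c\rho t)\ge c\,\mathbb P\big(\max_{j\le J}Y_j>t\big)\ge c\Big(\mathbb P(Y^*>t)-Ct^{-p}\sum_{j>J}u(j)^p\Big)\ge ct^{-q}.$$

The last step uses Proposition 5.2(b) and (5.3), with $p$ close to $q$. Integrating in $t$ gives $\mathbb E[1\wedge(Y_n^\nu)^2]\ge c\Theta$. By (5.4) and (3.2), $G\ge c\Theta$. □

## 6. Three replicas and proof of Theorem 2.4.

Throughout this section $\beta=\beta_2$ and $\alpha<1/2$. We organize the third moment as in [5]. Expand

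$$W_N=\sum_{S\subset[1,N]}\mathbf P(S\subset\tau)\prod_{n\in S}\xi_n.$$

In a nonzero term of $\mathbb EW_N^3$, every site that is used belongs to two or three of the three sets. Label it accordingly by $12$, $13$, $23$ or $123$. A pair site has weight $\sigma^2$, and a triple site has weight $\mathbb E\xi_1^3=3\sigma^4+\sigma^6$. All terms are nonnegative.

Group the sites into *runs*. A run is either a maximal string of successive sites with the same pair label, or a single triple site. Let $x_j\ge0$ be the span of the $j$th run, and let $y_j\ge1$ be its distance from the previous run, or from $0$ if $j=1$.

Summing over the interior of a pair run gives the weight $\sigma^2d(x_j)$. In addition, each replica in the label of a run contributes an *entrance factor*, equal to $u$ evaluated at the distance from that replica's previous site. If all $k$ runs are pair runs, there are $3\cdot2^{k-1}$ choices of labels, each with weight

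$$u(y_1)^2\prod_{j=1}^k\sigma^2d(x_j)\prod_{j=1}^{k-1}u(y_{j+1})\,u(y_j+x_j+y_{j+1}).\tag{6.1}$$

6.1. *Proof of part (a).* Suppose that $\alpha\le2/5$ and $q>2$. We have $S_1(R)=R^{\alpha+o(1)}$ and, by (3.6), $S_2(R)=R^{1-2\alpha+o(1)}$. Interpolate between $S_1$ and $S_p$ by Hölder's inequality, use (4.2), and let $p\uparrow q$. This gives

$$1-2\alpha\le\alpha\,\frac{q-2}{q-1}.$$

It follows that $\alpha>1/3$ and $q\ge3$, so that $\|W_N\|_3\le\sum_{j\le N}\|Z_j\|_3\le N+1$. We contradict this by showing that $\mathbb EW_N^3$ grows exponentially.

In (6.1), restrict all $y_j$ to $[R,e^MR]$ and impose $x_j\le y_j+y_{j+1}$ for $j<k$, with $x_k=0$. The sum is then governed by powers of the finite matrix

$$\mathcal K(y,y')=2u(y')\sum_{x=0}^{y+y'}\sigma^2d(x)\,u(y+x+y').$$

By (3.6), as $R\to\infty$ with $M$ fixed,

$$\mathcal K(y,y')\ge(1-o(1))\,2^\alpha\frac{\sin(2\pi\alpha)}\pi\,(y')^{\alpha-1}(y+y')^{-\alpha}.$$

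With the substitution $y'=ye^s$, we obtain, uniformly in $y$,

$$\sum_{y'}\mathcal K(y,y')\Big(\frac y{y'}\Big)^{\alpha/2}\ge(1-o(1))\,2^\alpha\frac{\sin(2\pi\alpha)}\pi\int_0^M\frac{ds}{(2\cosh(s/2))^\alpha}.$$

The integrand is at least $e^{-\alpha s/2}-\alpha e^{-s}$, so its integral over $(0,\infty)$ is at least $2/\alpha-\alpha\ge4.6$. Also

$$2^{1/3}\cdot\frac{\sin(4\pi/5)}{\pi}\cdot4.6>1.08.$$

Thus $\mathcal K$ has spectral radius greater than $1$ for suitable $M$ and $R$. Since $k$ such runs fit in a length $O(k)$, the third moment grows exponentially. Therefore $q(\beta_2)=2$, and Theorem 2.2 applies. □

6.2. *Proof of part (b).* Put $\varepsilon=1-2\alpha$ and $w(n)=n^{\alpha-1}$, and assume $\alpha\ge1/3$. Constants now depend only on $A$. By (3.6),

$$\sum_{x=0}^N\sigma^2d(x)\le A^2\varepsilon(N+1)^\varepsilon.\tag{6.2}$$

In particular $\sigma^2\le1$ for small $\varepsilon$, and a triple run has weight at most $4\sigma^2d(0)$.

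We claim that the entrance factors supply, for each $j<k$, a factor at most $Cw(y_{j+1})w(y_j+x_j+y_{j+1})$.

If run $j$ is a pair run, then run $j+1$ contains a replica that is absent from run $j$. Two of the entrance factors of run $j+1$ then give the claim.

If run $j$ is a triple run, then $x_j=0$, and its third entrance factor is still unused. We combine it with two entrance factors of run $j+1$ and use

$$w(y_j)w(y_{j+1})^2\le2w(y_{j+1})w(y_j+y_{j+1}).$$

This proves the claim. All remaining entrance factors are at most $1$.

A dyadic decomposition and (6.2) give

$$\sum_{x\ge0}\sigma^2d(x)w(z+x)\le A^2\varepsilon\sum_{i\ge0}(2^iz)^{\alpha-1}(2^{i+1}z)^\varepsilon\le C\varepsilon z^{-\alpha}.$$

So each additional run, including the choice of its label, costs at most the kernel $C\varepsilon(y')^{\alpha-1}(y+y')^{-\alpha}$. Uniformly in $\alpha\in[1/3,1/2]$,

$$\sum_{y'\ge1}(y')^{\alpha-1}(y+y')^{-\alpha}(y')^{-1/4}\le16\,y^{-1/4}.$$

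Insert $1\le N^{1/4}y_k^{-1/4}$ and sum over $y_k,\dots,y_2$ in turn. The sums over $y_1\le N$ and $x_k\le N$ contribute at most $CN^2$. We obtain

$$\mathbb EW_N^3\le1+CN^3\sum_{k\ge1}(C\varepsilon)^{k-1}.$$

For small $\varepsilon$, the sequence $\mathbb EZ_N^3\le\mathbb EW_N^3$ thus grows at most polynomially. So $q(\beta_2)\ge3$, and Theorem 2.2 gives $\beta_c=\beta_2$. □

## 7. On the tilted renewal sequence.

PROOF OF LEMMA 3.1. (a) By the exponential Markov inequality,

$$\mathbf P(|\tau\cap[1,N]|\ge k)=\mathbf P(\tau_k\le N)\le e^{\mathrm F(0,2r\Delta)N-2r\Delta k}.$$

By (2.3), $\mathrm F(0,2r\Delta)\le C_rb$, and the claim follows.

(b) Every $\nu\in\mathcal A_b\subset\mathcal A_0$ satisfies $\nu(j)\le C_0/j$. Splitting the sum at $n/2$ gives

$$(\nu*u)(n)=\sum_{j=1}^n\nu(j)u(n-j)\le Cu(n)+\frac Cn\sum_{i\le n}u(i)\le Cu(n).\tag{7.1}$$

This settles the case $b=0$.

Let $b>0$, $n\le\ell$ and $m=\lfloor n/2\rfloor$. By the Cauchy–Schwarz inequality and time reversal,

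$$u_b(n)\le\mathbf E[e^{\Delta|\tau\cap[1,n]|};n\in\tau]\le e^\Delta\,\mathbf E[e^{2\Delta|\tau\cap[1,m]|};n\in\tau]\le Cu(n).$$

In the last step we conditioned on $\tau\cap[0,m]$ and used (7.1) and part (a). By (7.1) again, $u_b^\nu(n)\le Cu(n)$ for $n\le\ell$.

Since $\nu(j+i\ell)\le C_0e^{-i}\nu(j)$, we have $\nu([1,\ell])\ge c$. Also $u_b(i)\ge e^{-bi}u(i)\ge cu(\ell)$ for $i\le\ell$. Hence $u_b^\nu(\ell)\asymp u(\ell)\asymp\rho$. For $n>\ell$, apply the Markov property, without disorder, at time $n-\ell$.

(c) Put $v_b=u_b-\rho$. Giacomin and Toninelli prove that, under (2.2), $\rho=\lim_nu_b(n)$ and

$$\lim_{b\searrow0}\sum_{n\ge0}v_b(n)^2=\sum_{n\ge0}u(n)^2$$

[13, (5.13), (5.47), (5.48)]. Since $v_b\to u$ pointwise, the convergence holds in $\ell^2$. Now write

$$u_b^\nu(n)-\rho=(\nu*u)(n)+(\nu*(v_b-u))(n)-\rho\,\nu((n,\infty)).$$

The first term is bounded by (7.1). The second has $\ell^2$ norm at most $\|v_b-u\|_{\ell^2}\to0$. For the third, $\nu((n,\infty))\le C_0e^{-bn}$, so its squared norm is at most $C\rho^2/b$, which tends to $0$ by (2.3). □
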